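\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\bZ}{\mathbb Z}
\newcommand{\bR}{\mathbb R}
\newcommand{\ind}{\mathbf 1}
\newcommand{\cH}{\mathcal H}
\newcommand{\cG}{\mathcal G}
\newcommand{\wt}[1]{\langle #1\rangle}
\newcommand{\abs}[1]{\lvert #1\rvert}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\dist}{dist}

\numberwithin{equation}{section}
\allowdisplaybreaks[1]

\begin{document}

\title[Density fluctuations for attractive systems]{Density fluctuation
bounds for attractive particle systems without product measures}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{misanthrope process, $K$-exclusion, invariant distribution,
roughness exponent, second class particle, coupling, variance bound}
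\subjclass[2020]{60K35, 82C22}

\begin{abstract}
We bound the stationary variance of the number of particles in an interval
for one-dimensional attractive nearest-neighbor misanthrope processes,
whose invariant distributions are in general unknown. The variance is at
most that of the constant-rate zero range process, and at least that of
simple exclusion at the fractional part of the density. Consequently the
roughness exponent is $1/2$ at every noninteger density and at most $1/2$
at every density.
\end{abstract}
\maketitle

\section{Introduction}

In a misanthrope process particles move between neighboring sites of $\bZ$
at a rate that depends on the occupation of the departure site and the
arrival site. The process is attractive if this rate increases with the
former and decreases with the latter. The partial sums of the occupation
variables form an interface that evolves by deposition and evaporation.
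Scaling theory \cite{KPZ} predicts that the stationary interface has
roughness exponent $1/2$. In other words, the number of particles in $r$
consecutive sites should fluctuate on the scale $\sqrt r$. This is the
static input from which the exponents $1/3$ and $2/3$ are predicted.

If the rates satisfy certain algebraic identities, then the process has
product invariant distributions \cite{CT} and the prediction is immediate.
For general rates the invariant distributions are not known. The standard
example is asymmetric $K$-exclusion \cite{Sep}, which for $K=2$ is the
restricted solid-on-solid model \cite{KK}. Hydrodynamic limits have been
proved without this knowledge \cite{Sep,Rez,BGRS}. However, the general
theory gives only that the extremal equilibria are indexed by some closed
set of densities (\cite[Proposition 3.1]{BGRS}, see also the survey
\cite{BGRS2}). It says nothing about the size of their fluctuations.

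This paper proves the predicted upper bound at all densities and the
predicted lower bound at all noninteger densities. Two features of the
result deserve mention.

\medskip

(i) The bounds do not depend on the rates. They hold on finite rings, and
each is attained by a classical process. There is no assumption on the
asymmetry or on the shape of the flux.

\medskip

(ii) The proof obtains no description of the invariant distribution.
Instead we insert a site into the ring, or delete one, and slide the
resulting defect once around. This joins the interface to its own translate
by a path of unit steps. A sum of covariances is the mean weight of this
path, for a weight defined in terms of second class particles. The dynamics
moves the mean weight monotonically toward zero, upward after an insertion
and downward after a deletion.

\medskip

We first describe the setting.

\medskip

{\bf Definition and graphical construction.}
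Fix an integer $K\ge1$ and two functions $p,q:\{0,\dots,K\}^2\to[0,1]$. The
state is a configuration $\eta=(\eta_i)$ with $\eta_i\in\{0,\dots,K\}$,
indexed by $\bZ$ or by a ring $\bZ/L\bZ$. A particle jumps from $i$ to
$i+1$ at rate $p(\eta_i,\eta_{i+1})$ and from $i$ to $i-1$ at rate
$q(\eta_i,\eta_{i-1})$. We assume the following.
\begin{enumerate}
\item[(A1)] $p(x,y)=q(x,y)=0$ if $x=0$ or $y=K$.
\item[(A2)] $p$ and $q$ are nondecreasing in $x$ and nonincreasing in $y$.
\item[(A3)] $p(1,K-1)>0$.
\end{enumerate}
If $q$ satisfies (A3) and $p$ does not, reflect the lattice. In
$K$-exclusion both rates are multiples of $\ind\{x\ge1,\,y\le K-1\}$.

Each edge $(i,i+1)$ has an independent Poisson clock of rate $2$. Each ring
of a clock carries an independent mark, uniform on $\{+,-\}\times(0,1)$.
Mark $(+,u)$ moves a particle from $i$ to $i+1$ if
$u<p(\eta_i,\eta_{i+1})$. Mark $(-,u)$ moves a particle from $i+1$ to $i$
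if $u<q(\eta_{i+1},\eta_i)$. Processes that use the same clocks and marks
are in {\sl basic coupling}. Up to time $t$, no information crosses an edge
whose clock has not rung. The distance to the nearest such edge on either
side has a geometric tail. We refer to this as {\sl finite propagation}.
See \cite{Lig85} for the general theory.

\medskip

{\bf Invariant distributions.}
On a ring of $L$ sites with $k$ particles there is a unique stationary
distribution $\nu_{L,k}$ (Lemma \ref{lm:coal}). By uniqueness it is
rotation invariant. On $\bZ$ an {\sl equilibrium} is a translation
invariant stationary distribution. Write
\[
N_r=\eta_1+\dots+\eta_r .
\]
An equilibrium {\sl has density $\rho$} if $N_r/r\to\rho$ almost surely.
Throughout, $\theta=\rho-\lfloor\rho\rfloor$ is the fractional part of the
density.

\medskip

Here is the main result.

\begin{theorem}\label{th:ring}
Assume {\rm(A1)--(A3)}. Let $L\ge4$, $0\le k\le KL$, $\rho=k/L$ and
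$1\le r\le L$.

{\rm(Upper bound)} Under $\nu_{L,k}$,
\begin{equation}\label{eq:ub}
\Var N_r\;\le\;\rho(1+\rho)\,\frac{r(L-r)}{L+1}.
\end{equation}

{\rm(Lower bound)} Under $\nu_{L,k}$,
\begin{equation}\label{eq:lb}
\Var N_r\;\ge\;\theta(1-\theta)\,\frac{r(L-r)}{L-1}.
\end{equation}
\end{theorem}

The theorem also covers attractive processes with unbounded occupation
numbers, because on a ring with $k$ particles we may take $K=k$ and rescale
time. For the constant-rate zero range process $\nu_{L,k}$ is uniform on
all configurations with $k$ particles, and \eqref{eq:ub} is an equality.
For simple exclusion $N_r$ is hypergeometric, and \eqref{eq:lb} is an
equality. Thus the extreme cases are Bose--Einstein and Fermi--Dirac
statistics.

On the line we also obtain tail bounds.

\begin{theorem}\label{th:line}
Assume {\rm(A1)--(A3)}. For each $\rho\in[0,K]$ there is exactly one
equilibrium $\nu^\rho$ with density $\rho$. It is ergodic under
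translations, and it is the weak limit of $\nu_{L,k}$ as $L\to\infty$ and
$k/L\to\rho$. For all $r\ge1$ and $y\ge0$,
\begin{equation}\label{eq:varline}
\theta(1-\theta)\,r\;\le\;\Var^\rho N_r\;\le\;\rho(1+\rho)\,r
\end{equation}
and
\begin{equation}\label{eq:tail}
\nu^\rho\bigl\{\abs{N_r-\rho r}\ge y\sqrt r\,\bigr\}
\;\le\;2\exp\Bigl(-\frac{y^2}{3K(K+1)}\Bigr).
\end{equation}
If $\rho\notin\bZ$ and $m>0$, there are constants $0<C_1,C_2<\infty$ that
depend only on $K$, $\theta$ and $m$ such that, for all $r\ge 1$,
\begin{equation}\label{eq:mom}
C_1r^{m/2}\;\le\;E^\rho\abs{N_r-\rho r}^m\;\le\;C_2r^{m/2}.
\end{equation}
\end{theorem}

We know of no earlier variance bound of order $r$, from either side, for
asymmetric $K$-exclusion with $K\ge2$. That all densities occur is a
by-product of \eqref{eq:ub}.

At integer densities our lower bound is void, and no positive bound that is
independent of the rates can hold there. For example, let $K=2$, $p=q$,
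$p(1,1)=\varepsilon$ and $p(1,0)=p(2,0)=p(2,1)=1$. Then $\nu^1$ is the
reversible product measure with marginal proportional to
$(\sqrt\varepsilon,1,\sqrt\varepsilon)$, and
$\Var^1N_r\le2\sqrt\varepsilon\,r$. We expect a lower bound of order $r$
with a rate-dependent constant for $\rho\in\{1,\dots,K-1\}$, but we do not
prove it. Nor do we prove that $r^{-1}\Var^\rho N_r$ converges.

\medskip

{\bf Related work.}
Bal\'azs and Sepp\"al\"ainen \cite{BS} bound current fluctuations by
counting particles in couplings that keep second class particles ordered.
That argument and its extensions \cite{BKS,KSZ} start from product
invariant distributions. In last-passage percolation the analogue of our
problem is the diffusive scaling of Busemann increments, see \cite{AK} and
\cite[Section 1.2]{KSZ}. According to \cite{KSZ}, preliminary preprints of
Armstrong and of Bou-Rabee, Yang and Zhang announce scaling limits for some
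first- and last-passage models, including a Brownian limit for Busemann
increments. Those models are defined by optimization over paths, and no
such representation is available for general rates $p$ and $q$.

For the KPZ equation, Gu and Quastel \cite{GQ} use an infinitesimal
translation and Gaussian integration by parts to reduce a covariance of
increments to an antisymmetric function of two paths. Our path from an
interface to its translate serves a similar purpose on the lattice. The
uniqueness argument of Section \ref{sc:line} is Liggett's \cite{Lig76}, as
used in \cite{BGRS}. The passage from a size-bias inequality to tail bounds
in Section \ref{sc:tail} follows the idea of Ghosh and Goldstein \cite{GG}.

\medskip

{\bf Organization of the paper.}
Section \ref{sc:heights} sets up the coupling of height functions. Section
\ref{sc:layers} defines the weight of a path and proves the inequality on
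which everything rests. Theorem \ref{th:ring} is proved in Section
\ref{sc:ring}, and Theorem \ref{th:line} in Sections \ref{sc:line} and
\ref{sc:tail}.

\medskip

{\bf Further notation.}
Intervals of sites such as $(\alpha,\gamma]$ consist of integers. $E^\rho$
and $\Var^\rho$ refer to $\nu^\rho$. Lebesgue measure on the space of
marks, with total mass $2$, is denoted by $\lambda$.

\section{Heights and second class particles}\label{sc:heights}

For $n\ge3$ and $k\in\bZ$ let
\[
\cH_{n,k}=\{g:\bZ\to\bZ\;:\;g_{i+n}=g_i+k\text{ for all }i\}.
\]
A height function $g\in\cH_{n,k}$ describes the configuration
$\eta_i=g_i-g_{i-1}$ on a ring of $n$ sites. We call $g$ {\sl admissible}
if $0\le\eta_i\le K$ for all $i$. Inadmissible functions will be needed, so
we extend $p$ and $q$ to $\bZ^2$ by replacing each argument with the
nearest point of $[0,K]$. This preserves (A2).

We identify each mark with a map $T:\bZ^3\to\bZ$, namely
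\[
T(a,m,b)=\begin{cases}
m-\ind\{u<p(m-a,\,b-m)\}&\text{for the mark }(+,u),\\
m+\ind\{u<q(b-m,\,m-a)\}&\text{for the mark }(-,u).
\end{cases}
\]
These maps satisfy
\begin{equation}\label{eq:mono}
\begin{gathered}
T\text{ is nondecreasing in each variable,}\\
T(a+1,m+1,b+1)=T(a,m,b)+1 .
\end{gathered}
\end{equation}
Monotonicity in $a$ and $b$ is (A2). Monotonicity in $m$ holds because, for
a given mark, $T-m$ takes values in a set of two consecutive integers. By
\eqref{eq:mono}, raising one argument by one raises $T$ by zero or one.

The {\sl update} $T_ig$ is obtained from $g$ by replacing $g_y$ with
$T(g_{y-1},g_y,g_{y+1})$ for all $y\in i+n\bZ$. This is the effect of mark
$T$ on edge $(i,i+1)$. Let $\Phi_t$ be the composition of the updates that
occur up to time $t$. It preserves the pointwise order and commutes with
adding constants.

For $\alpha\in\bZ$ define $\sigma^\alpha\in\cH_{n,1}$ by
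$\sigma^\alpha_i=\lceil(i-\alpha)/n\rceil$. Adding $\sigma^\alpha$ to a
height function adds a second class particle at site $\alpha+1$. If
$\alpha\le\gamma\le\alpha+n$, then $\sigma^\alpha-\sigma^\gamma$ is the
indicator of $(\alpha,\gamma]+n\bZ$.

A {\sl layer} is a pair $(g,g')$ in $\cH_{n,k}$ with
$g'=g+\sigma^\alpha-\sigma^\gamma$ for some $\alpha\le\gamma\le\alpha+n$.
Its length is $\gamma-\alpha$, and it is {\sl trivial} if the length is $0$
or $n$. A point $\beta\in[\alpha,\gamma]$ cuts the layer into two parts,
and either part can be added first. We call $(g,g^*,g')$
\[
\begin{aligned}
&\text{a {\sl right triple} if}&g^*&=g+\sigma^\beta-\sigma^\gamma,\\
&\text{a {\sl left triple} if}&g^*&=g+\sigma^\alpha-\sigma^\beta.
\end{aligned}
\]

\begin{lemma}\label{lm:triples}
An update $T_i$ maps layers to layers, right triples to right triples, and
left triples to left triples. It changes the length of a layer by at most
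one, and only if $i\in\{\alpha,\alpha+1,\gamma,\gamma+1\}+n\bZ$.
\end{lemma}

\begin{proof}
For a height function $\xi$ let $d=T_i(\xi+\sigma^\alpha)-T_i\xi$. Off
$i+n\bZ$ we have $d=\sigma^\alpha$, and \eqref{eq:mono} gives
$\sigma^\alpha_{i-1}\le d_i\le\sigma^\alpha_{i+1}$. Thus $d$ is a
nondecreasing element of $\cH_{n,1}$, so $d=\sigma^{\alpha'}$ for some
$\alpha'$. Moreover $\alpha'=\alpha$ unless
$i\in\{\alpha,\alpha+1\}+n\bZ$. The same holds for
$d=T_i\xi-T_i(\xi-\sigma^\alpha)$.

Right and left triples are exactly the triples of the respective forms
\[
(\xi+\sigma^\gamma,\ \xi+\sigma^\beta,\ \xi+\sigma^\alpha)
\quad\text{and}\quad
(\xi-\sigma^\alpha,\ \xi-\sigma^\beta,\ \xi-\sigma^\gamma)
\]
that satisfy $g\le g^*\le g'\le g+1$. An update preserves both the forms
and the inequalities. The claim about layers follows by dropping $g^*$. The
length changes by at most one because only one entry per period is updated.
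\end{proof}

A {\sl forced jump} is a mark $(+,u)$ with $u<p(1,K-1)$. It moves a
particle from $i$ to $i+1$ whenever $\eta_i\ge1$ and $\eta_{i+1}\le K-1$.
Repeated forced jumps across the interior edges of a finite interval bring
any admissible configuration on that interval to the form
$(0,\dots,0,x,K,\dots,K)$. We call this {\sl packing}. The packed
configuration is a coordinatewise nondecreasing function of the number of
particles in the interval.

\begin{lemma}\label{lm:coal}
Let $0\le k\le Kn$ and $g,g'\in\cH_{n,k}$. The increments of $\Phi_tg$ and
$\Phi_tg'$ range over a finite set of configurations, and almost surely
they agree for all large $t$.
\end{lemma}

\begin{proof}
Particles jump only from sites with $\eta_i\ge1$ to sites with
$\eta_i\le K-1$. Hence the excess $\sum_{i=1}^n\dist(\eta_i,[0,K])$ never
increases, and the pair of configurations is a finite Markov chain. It
suffices to show that the diagonal can be reached from every state.

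Suppose some site has more than $K$ particles. Since $k\le Kn$, there are
sites $x<y$ with $\eta_x>K$, $\eta_y<K$, and exactly $K$ particles at each
site in between. Forced jumps across $(y-1,y),\dots,(x,x+1)$, in this
order, lower the excess. Suppose instead that some site is negative. Since
$k\ge0$, there are $x<y$ with $\eta_x>0$, $\eta_y<0$, and zeros in between.
The same jumps in the opposite order lower the excess. So we can make first
one and then the other configuration admissible. Packing on $[1,n]$ then
makes them equal.
\end{proof}

In particular, $\nu_{L,k}$ is unique, and if $0\le k\le Kn$ then every
layer in $\cH_{n,k}$ eventually becomes trivial.

\section{An inequality for layers}\label{sc:layers}

Fix $n\ge3$ and $0\le k\le Kn$. Let $\ell_1,\ell_2\ge1$ be integers and let
$\psi:\bZ\to\bR$ be nondecreasing. Write a layer in $\cH_{n,k}$ as
$(g,g')=(\xi+\sigma^\gamma,\xi+\sigma^\alpha)$. Thus a second class
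particle moves from site $\gamma+1$ to site $\alpha+1$ in the
{\sl background} $\xi\in\cH_{n,k-1}$. For each edge that it crosses we
count the background particles nearby, and set
\begin{equation}\label{eq:W}
W(g,g')=\sum_{x\in(\alpha,\gamma]}\psi(\xi_{x+\ell_2}-\xi_{x-\ell_1}).
\end{equation}
For a nontrivial layer $(\alpha,\gamma)$ is determined up to a common shift
by a multiple of $n$, so $W$ is well defined. For trivial layers we put
$W=0$.

The {\sl linear case} is
\begin{equation}\label{eq:linear}
\ell_1=\ell_2=\ell\le n/2,\qquad \psi(y)=y-\frac{2\ell(k-1)}n .
\end{equation}
The sum of $\xi_{x+\ell}-\xi_{x-\ell}$ over a period is $2\ell(k-1)$. Hence
in the linear case \eqref{eq:W} is valid for trivial layers too, however
they are represented.

\begin{lemma}\label{lm:W}
Consider a triple whose outer layer $(g,g')$ has length $\gamma-\alpha$.
Assume either \eqref{eq:linear} or $\gamma-\alpha\le n-\ell_1-\ell_2$. Then
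\begin{align}
W(g,g^*)+W(g^*,g')&=W(g,g')&&\text{for a right triple,}\label{eq:right}\\
W(g,g^*)+W(g^*,g')&\le W(g,g')&&\text{for a left triple.}\label{eq:left}
\end{align}
\end{lemma}

\begin{proof}
In a right triple all three layers have the same background, and
\eqref{eq:right} follows.

For a left triple let $A=(\alpha,\beta]$ and $B=(\beta,\gamma]$, and let
$\ind_A$ and $\ind_B$ be the indicators of $A+n\bZ$ and $B+n\bZ$. The layer
$(g,g^*)$ occupies $A$ and has background $\xi-\ind_B$. The layer
$(g^*,g')$ occupies $B$ and has background $\xi+\ind_A$. So, compared with
\eqref{eq:W}, the argument of $\psi$ changes by
\begin{equation}\label{eq:change}
\begin{aligned}
&\ind_B(x-\ell_1)-\ind_B(x+\ell_2)&&\text{for }x\in A,\\
&\ind_A(x+\ell_2)-\ind_A(x-\ell_1)&&\text{for }x\in B.
\end{aligned}
\end{equation}
If $\gamma-\alpha\le n-\ell_1-\ell_2$, the first term on each line
vanishes. Then \eqref{eq:left} holds because $\psi$ is nondecreasing.

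In the linear case the sum of the changes \eqref{eq:change} is
$2R(n-\ell)-2R(\ell)$, where
\[
R(d)=\#\{(x,y)\in A\times B:y-x=d\}
=\bigl(\min\{d,\ \abs A,\ \abs B,\ \gamma-\alpha-d\}\bigr)^+ .
\]
Since $\gamma-\alpha\le n$ and $2\ell\le n$, the number
$\gamma-\alpha-(n-\ell)$ is at most $\ell$ and at most
$\gamma-\alpha-\ell$. Therefore $R(n-\ell)\le R(\ell)$.
\end{proof}

From here until Section \ref{sc:tail} we are in the linear case. For a
layer define
\[
W_t(g,g')=E\,W(\Phi_tg,\Phi_tg').
\]
By Lemma \ref{lm:triples}, relations \eqref{eq:right} and \eqref{eq:left}
hold for $W_t$. By Lemma \ref{lm:coal}, $W_t(g,g')\to0$ as $t\to\infty$,
and we have the backward equation of a finite Markov chain:
\begin{equation}\label{eq:back}
\partial_tW_t(g,g')=\sum_{i=1}^n\int
\bigl[W_t(T_ig,T_ig')-W_t(g,g')\bigr]\,\lambda(dT).
\end{equation}
Translating a layer horizontally or vertically does not change $W_t$. We
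may therefore describe height functions by listing their consecutive
entries, without saying where the origin is. Every modification of a list
is understood to be repeated in each period.

\medskip

{\bf Weights of paths.}
Let $\delta_x$ be the indicator of $x+n\bZ$. The {\sl unit step} from $g$
to $g+\delta_x$ has weight $W_t(g,g+\delta_x)$, and the reversed step has
the opposite weight. The weight $\wt\Gamma_t$ of a path $\Gamma$ of unit
steps is the sum of the weights of its steps. We often omit the index $t$.
A path is {\sl monotone} if all its steps go up or all go down.

A {\sl plane} is the set of height functions obtained by giving arbitrary
values $(v,w)\in\bZ^2$ to two adjacent entries $(g_x,g_{x+1})$ while the
other entries stay fixed. In a given plane, $[P_0,P_1,\dots,P_m]$ denotes
the weight of the polygonal path with axis-parallel sides and successive
corners $P_0,\dots,P_m$.

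\begin{lemma}\label{lm:plane}
If $\Gamma$ is a monotone path in a plane from $(v,w)$ to $(v',w')$, then
\[
[(v,w),(v',w),(v',w')]\;\le\;\wt\Gamma\;\le\;[(v,w),(v,w'),(v',w')].
\]
\end{lemma}

\begin{proof}
Let $g$ and $g'$ be the corners $(v,w)$ and $(v+1,w+1)$ of a unit square.
The two routes from $g$ to $g'$ form a left and a right triple, so
\begin{equation}\label{eq:square}
\begin{split}
[(v,w),(v+1,w),(v+1,w+1)]&\le W_t(g,g')\\
&=[(v,w),(v,w+1),(v+1,w+1)].
\end{split}
\end{equation}
An upward path can be deformed into either extreme path one unit square at
a time, and \eqref{eq:square} gives the two bounds. For a downward path
apply them to the reversed path and change signs.
\end{proof}

\medskip

{\bf Evolution of segments.}
A {\sl segment} is a monotone path along which only one entry changes. We
call that entry {\sl free}. The {\sl image} $T_iS$ of a segment $S$ is the
path obtained by applying $T_i$ to every vertex. There are three cases.

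If $i$ is the free entry, then $T_iS$ is the segment that joins the images
of the two endpoints.

If $i$ is adjacent to the free entry, then the images lie in the plane of
these two entries. Consecutive images differ by a unit step or by a
diagonal step. We replace a diagonal step between $(v,w)$ and $(v+1,w+1)$
with the two unit steps through $(v,w+1)$. Then $T_iS$ is a monotone path.

For any other $i$, the image is the same segment with one fixed entry
updated.

By the equality in \eqref{eq:square}, the weight of the two steps that
replace a diagonal is the value of $\pm W_t$ on that diagonal. So summing
\eqref{eq:back} over the steps of $S$ gives
\begin{equation}\label{eq:seg}
\partial_t\wt S_t=\sum_{i=1}^n\int
\bigl[\wt{T_iS}_t-\wt S_t\bigr]\,\lambda(dT),
\qquad\lim_{t\to\infty}\wt S_t=0.
\end{equation}

\section{Variance bounds on the ring}\label{sc:ring}

This section proves Theorem \ref{th:ring}. Let $h\in\cH_{L,k}$ be
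admissible, with increments $\eta$. On functions of $\eta$ the generator is
\[
\cG f(h)=\sum_{y=1}^L\int\bigl[f(T_yh)-f(h)\bigr]\,\lambda(dT).
\]
Expectations are taken under $\nu_{L,k}$, so $E\,\cG f=0$. Put
\[
V(\ell)=\sum_{\abs i\le\ell}\Cov(\eta_0,\eta_i).
\]
By rotation invariance,
\begin{equation}\label{eq:sumV}
\Var N_r=\sum_{\abs i<r}(r-\abs i)\Cov(\eta_0,\eta_i)
=\sum_{\ell=0}^{r-1}V(\ell).
\end{equation}
Since $N_r$ has the distribution of $k-N_{L-r}$, we may assume $r\le L/2$.

\subsection{Upper bound}\label{sc:ub}

We insert a site, and so work in $\cH_{n,k}$ with $n=L+1$. Let $S_z(h)$ be
the segment
\[
(\dots,h_{z-1},h_z,\,w,\,h_{z+1},h_{z+2},\dots),
\qquad w\text{ runs from }h_z\text{ to }h_{z+1}.
\]
In terms of particles, site $z+1$ is split in two, and its particles pass
one at a time from the right half to the left half. Define
\[
I_t(h)=\sum_{z=1}^L\wt{S_z(h)}_t .
\]
This is a function of $\eta$.

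\begin{lemma}\label{lm:ins}
$\partial_tI_t\ge\cG I_t$.
\end{lemma}

\begin{proof}
Fix a mark $T$. Of the $L+1$ images of $S_z(h)$ in \eqref{eq:seg}, three
come from updating the free entry or one of its neighbors. Call these the
{\sl near images}. The other $L-2$ images are the segments $S_z(T_yh)$ with
$y\not\equiv z,z+1$ modulo $L$, and they appear in $\cG I_t$ as well. Hence
it suffices to show that the total weight of the near images, summed over
$z$, is at least
\begin{equation}\label{eq:goal}
\sum_{z=1}^L\bigl(\wt{S_z(h)}+\wt{S_{z-1}(T_zh)}+\wt{S_z(T_zh)}\bigr).
\end{equation}

Let $\Pi_z$ be the plane obtained from $h$ by replacing the entry $h_z$
with two entries $(v,w)$. We sort the terms according to these planes. Fix
$z$, write $(a,m,b)=(h_{z-1},h_z,h_{z+1})$, and set
\[
m'=T(a,m,b),\qquad m^-=T(a,m,m),\qquad m^+=T(m,m,b).
\]
Since $a\le m\le b$, monotonicity gives $m^-\le m'\le m^+$. No particle
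leaves an empty site, so also $m^-\le m\le m^+$.

In $\Pi_z$ the segment $S_{z-1}(h)$ runs from $(a,m)$ to $(m,m)$, and
$S_z(h)$ runs from $(m,m)$ to $(m,b)$. Updating the right neighbor of the
free entry of $S_{z-1}(h)$ gives an upward path $X$ from $(a,m')$ to
$(m,m^+)$. Updating the left neighbor of the free entry of $S_z(h)$ gives
an upward path $Y$ from $(m^-,m)$ to $(m',b)$.

Updating the free entry of a segment only moves its endpoints. It moves the
initial point of $S_z(h)$ to $(m,m^+)$ and the final point of $S_{z-1}(h)$
to $(m^-,m)$. So the total weight of these images is $\sum_z\wt{S_z(h)}$
plus, for each $z$, the term $[(m,m^+),(m,m),(m^-,m)]$ in $\Pi_z$.

Finally, $S_{z-1}(T_zh)$ and $S_z(T_zh)$ form the path in $\Pi_z$ with
corners $(a,m')$, $(m',m')$, $(m',b)$. The bound \eqref{eq:goal} therefore
follows from
\begin{equation}\label{eq:local}
\wt X+[(m,m^+),(m,m),(m^-,m)]+\wt Y\;\ge\;[(a,m'),(m',m'),(m',b)].
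\end{equation}

\medskip

{\bf Case 1.} $m'=m$. By Lemma \ref{lm:plane},
\[
\wt X\ge[(a,m),(m,m),(m,m^+)],\qquad
\wt Y\ge[(m^-,m),(m,m),(m,b)].
\]
The excursions to $(m,m^+)$ and $(m^-,m)$ cancel against the middle term of
\eqref{eq:local}. What remains is its right-hand side.

\medskip

{\bf Case 2.} $m'=m+1$. This mark never lowers a height, so $m^-=m$ and
$m^+=m+1$. Also $b>m$, because a particle has left site $z+1$. The middle
term of \eqref{eq:local} is the single step from $(m,m+1)$ to $(m,m)$. By
our convention for diagonals, the first unit step of $Y$ goes from $(m,m)$
to $(m,m+1)$. These two steps cancel. What remains on the left of
\eqref{eq:local} is the weight of an upward path from $(a,m')$ to $(m',b)$,
and Lemma \ref{lm:plane} applies.

\medskip

{\bf Case 3.} $m'=m-1$. Now $m^-=m-1$, $m^+=m$ and $a<m$. The middle term
is the step from $(m,m)$ to $(m-1,m)$. By the convention for diagonals, the
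last unit step of $X$ goes from $(m-1,m)$ to $(m,m)$. Again the two steps
cancel and leave an upward path from $(a,m')$ to $(m',b)$.
\end{proof}

By Lemma \ref{lm:ins} and stationarity, $EI_t$ is nondecreasing in $t$. By
\eqref{eq:seg} it tends to zero. Hence $EI_0\le0$.

It remains to compute $I_0$. A unit step at $x$ has background
$g-\sigma^x$. So for $\ell_1,\ell_2<n$,
\begin{equation}\label{eq:unit}
W(g,g+\delta_x)=\psi(g_{x+\ell_2}-g_{x-\ell_1}-1).
\end{equation}
The segment $S_z(h)$ has $\eta_{z+1}$ steps, each of weight
$\psi(h_{z+\ell_2}-h_{z+1-\ell_1}-1)$ at time zero. Thus
\begin{equation}\label{eq:I0}
\frac1L\,EI_0=E\Bigl[\eta_0\,
\psi\Bigl(\sum_{-\ell_1<i<\ell_2}\eta_i-1\Bigr)\Bigr].
\end{equation}
With \eqref{eq:linear}, the inequality $EI_0\le0$ reads
\[
V(\ell-1)+(2\ell-1)\rho^2-\rho-\frac{2\ell\rho(\rho L-1)}{L+1}\le0 .
\]
This rearranges to
\[
V(\ell-1)\le\rho(1+\rho)\Bigl(1-\frac{2\ell}{L+1}\Bigr),
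\qquad1\le\ell\le\frac{L+1}2 .
\]
Sum over $\ell=1,\dots,r$ and use \eqref{eq:sumV} to get \eqref{eq:ub}.

\subsection{Lower bound}\label{sc:lb}

We may assume $\theta>0$. Let $j=\lfloor\rho\rfloor\le K-1$ and subtract
$j$ from every occupation variable. This replaces $h_i$ with $h_i-ji$ and
$T(a,m,b)$ with $T(a-j,m,b+j)$. It affects neither \eqref{eq:mono} nor the
covariances. We keep the old notation, so that now $E\eta_0=\theta$ and
$h\in\cH_{L,\theta L}$.

This time we delete a site, and work in $\cH_{n,\theta L}$ with $n=L-1$.
Adding $j$ back to each of these $n$ sites gives $\theta L+jn$ particles.
This number lies in $[0,Kn]$ because $\theta L\le n$. So Lemma
\ref{lm:coal} applies. Apart from that lemma, Section \ref{sc:layers} used
only \eqref{eq:mono}, and so its results are available here.

Let $S'_z(h)$ be the segment
\[
(\dots,h_{z-2},h_{z-1},\,w,\,h_{z+2},h_{z+3},\dots),
\qquad w\text{ runs from }h_z\text{ to }h_{z+1}.
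\]
It may run upward or downward. Define
\[
D_t(h)=\sum_{z=1}^L\wt{S'_z(h)}_t .
\]

\begin{lemma}\label{lm:del}
$\partial_tD_t\le\cG D_t$.
\end{lemma}

\begin{proof}
Let $U_z(w,w')$ be the weight of the segment with the same fixed entries as
$S'_z(h)$ whose free entry runs from $w$ to $w'$. Then
\begin{equation}\label{eq:add}
U_z(w,w')+U_z(w',w'')=U_z(w,w'').
\end{equation}
Fix a mark $T$ and write
\begin{gather*}
h'_y=T(h_{y-1},h_y,h_{y+1}),\\
h^+_y=T(h_{y-1},h_y,h_{y+2}),\qquad h^-_y=T(h_{y-2},h_y,h_{y+1}).
\end{gather*}
We go through the $L-1$ images of $S'_z(h)$.

Updating the left neighbor of the free entry gives a monotone path from
$(h'_{z-1},h_z)$ to $(h^+_{z-1},h_{z+1})$ in the plane of these two
entries. By Lemma \ref{lm:plane} its weight is at most that of the path
through $(h'_{z-1},h_{z+1})$, which is
\[
\wt{S'_z(T_{z-1}h)}+U_{z-1}(h'_{z-1},h^+_{z-1}).
\]

Updating the right neighbor gives a monotone path from $(h_z,h^-_{z+2})$ to
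$(h_{z+1},h'_{z+2})$. Its weight is at most that of the path through
$(h_z,h'_{z+2})$, which is
\[
U_{z+1}(h^-_{z+2},h'_{z+2})+\wt{S'_z(T_{z+2}h)}.
\]

Updating the free entry gives a segment of weight $U_z(h^+_z,h^-_{z+1})$.
The remaining images are the segments $S'_z(T_yh)$ with
$y\not\equiv z-1,z,z+1,z+2$.

Sum over $z$ and collect the $U$-terms with the same index. By
\eqref{eq:add},
\begin{align*}
&U_z(h'_z,h^+_z)+U_z(h^+_z,h^-_{z+1})+U_z(h^-_{z+1},h'_{z+1})\\
&\qquad=U_z(h'_z,h_{z+1})+U_z(h_z,h'_{z+1})-U_z(h_z,h_{z+1})\\
&\qquad=\wt{S'_z(T_zh)}+\wt{S'_z(T_{z+1}h)}-\wt{S'_z(h)}.
\end{align*}
Hence the total weight of all the images is at most
$\sum_{y=1}^LD_t(T_yh)-D_t(h)$. Subtract $(L-1)D_t(h)$, integrate over $T$,
and apply \eqref{eq:seg}.
\end{proof}

So $ED_t$ is nonincreasing and tends to zero, whence $ED_0\ge0$. By
\eqref{eq:unit}, for either sign of $\eta_{z+1}$,
\[
\wt{S'_z(h)}_0=\eta_{z+1}
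\Bigl(h_{z+1+\ell}-h_{z-\ell}-1-\frac{2\ell(\theta L-1)}{L-1}\Bigr).
\]
Taking expectations gives
\[
V(\ell)+(2\ell+1)\theta^2-\theta-\frac{2\ell\theta(\theta L-1)}{L-1}\ge0,
\]
that is,
\[
V(\ell)\ge\theta(1-\theta)\Bigl(1-\frac{2\ell}{L-1}\Bigr),
\qquad1\le\ell\le\frac{L-1}2 .
\]
This also holds for $\ell=0$, because $\eta_0^2\ge\eta_0$ for an integer
$\eta_0$. Sum over $\ell=0,\dots,r-1$ to get \eqref{eq:lb}. The proof of
Theorem \ref{th:ring} is complete.

\section{Equilibria on the line}\label{sc:line}

Extend $\nu_{L,k}$ periodically to $\bZ$. Let $\nu$ be a weak limit point
as $L\to\infty$ and $k/L\to\rho$. Then $\nu$ is translation invariant. It
is stationary because local functions form a core for the generator
\cite{Lig85}, and on a given local function the generators of the line and
of a long ring agree. Since $\theta(1-\theta)$ is continuous in $\rho$,
Theorem \ref{th:ring} gives \eqref{eq:varline} for $\nu$. In particular
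$N_r/r\to\rho$ in $L^2$, and hence almost surely by the ergodic theorem. So
$\nu$ is an equilibrium with density $\rho$.

\begin{lemma}\label{lm:unique}
Let $\mu$ and $\mu'$ be equilibria with density $\rho$. Run $\eta$ and
$\eta'$ in basic coupling from the initial distribution $\mu\otimes\mu'$.
Then
\[
d(t)=E\abs{\eta_0(t)-\eta'_0(t)}\longrightarrow0\qquad\text{as }t\to\infty.
\]
\end{lemma}

\begin{proof}
Suppose a mark moves a particle from $x$ to a neighbor $y$ in $\eta$ but
not in $\eta'$. By (A2), $\eta_x>\eta'_x$ or $\eta_y<\eta'_y$. Hence no
update increases $\abs{\eta_x-\eta'_x}+\abs{\eta_y-\eta'_y}$. By
translation invariance $d(t)$ is nonincreasing.

Let $\pi$ be a limit point of the time averages of the joint distribution.
It is translation invariant and stationary for the coupled process. Under
$\pi$ the mean discrepancy is constant in time, so almost surely no update
strictly lowers the sum above.

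Suppose $\eta-\eta'$ takes both signs on some finite interval with positive
$\pi$-probability. Then with positive probability this interval is packed
before either of its boundary clocks rings. The packed configurations are
ordered, so the sum of $\abs{\eta_i-\eta'_i}$ over the interval has
strictly decreased. This is a contradiction. Thus $\eta\ge\eta'$ or
$\eta\le\eta'$, $\pi$-almost surely. Both configurations have spatial
average $\rho$, so the ergodic theorem gives
$\int\abs{\eta_0-\eta'_0}\,d\pi=0$. This integral equals $\lim d(t)$.
\end{proof}

The lemma gives $\mu=\mu'$. So $\nu^\rho$ is unique and
$\nu_{L,k}\to\nu^\rho$.

For ergodicity take $\mu=\mu'=\nu^\rho$. Let $\bar f$ be the spatial
average of the translates of a local function $f$. By finite propagation,
given $\eta(0)$, the translates of $f$ evaluated at $\eta(t)$ have
exponentially decaying covariances. Hence $\bar f(\eta(t))$ is almost
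surely a function of $\eta(0)$, and likewise for $\eta'$. So
$\bar f(\eta(t))$ and $\bar f(\eta'(t))$ are independent, with a common
distribution that does not depend on $t$. Their mean absolute difference is
at most $C(f)\,d(t)\to0$. Therefore $\bar f$ is constant, and $\nu^\rho$ is
ergodic.

\section{Tail and moment bounds}\label{sc:tail}

The remaining claims of Theorem \ref{th:line} come from the insertion
argument with a nonlinear $\psi$.

\begin{proposition}\label{pr:bias}
For every bounded nondecreasing $\psi:\bZ\to\bR$ and every $r\ge1$,
\[
E^\rho\bigl[N_r\,\psi(N_r-1)\bigr]\le\rho r\,E^\rho\psi(N_{r+1}).
\]
\end{proposition}

\begin{proof}
We may assume $\rho>0$. Let $\ell_1,\ell_2\ge1$ with $\ell_1+\ell_2=r+1$.
It suffices to prove
\begin{equation}\label{eq:onesite}
E^\rho\Bigl[\eta_0\,\psi\Bigl(\sum_{-\ell_1<i<\ell_2}\eta_i-1\Bigr)\Bigr]
\le\rho\,E^\rho\psi(N_{r+1}),
\end{equation}
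because the sum of these inequalities over $\ell_1=1,\dots,r$ is the claim.

\medskip

{\bf Step 1. A bound at finite time.}
Repeat Section \ref{sc:ub} on the ring, with $n=L+1$ and $W$ defined by the
present $\psi,\ell_1,\ell_2$. Fix $t$. By Lemma \ref{lm:triples}, a layer
of initial length $2$ has length at most $2+P$ during $[0,t]$, where $P$ is
a Poisson variable with mean $8t$. Also $\abs W\le n\|\psi\|_\infty$. So by
Lemma \ref{lm:W}, both relations in \eqref{eq:square} hold at all times up
to $t$ with an error of at most
\[
\varepsilon_L=3n\|\psi\|_\infty\,\mathrm{Prob}\{2+P>n-r-1\}.
\]
This tends to zero as $L\to\infty$. Equation \eqref{eq:back} remains exact.
For each $z$ and $T$, the proofs of the differential equation in
\eqref{eq:seg} and of Lemma \ref{lm:ins} use \eqref{eq:square} a number of
times that is bounded in terms of $K$. Consequently
\begin{equation}\label{eq:approx}
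L^{-1}EI_0\le L^{-1}EI_t+C(K)\,t\,\varepsilon_L .
\end{equation}
Let $L\to\infty$ with $k/L\to\rho$. By \eqref{eq:I0}, the left-hand side of
\eqref{eq:approx} converges to that of \eqref{eq:onesite}.

To describe the limit of the right-hand side, let $h$ be a height function
on $\bZ$ with $h_0=0$ and increments $\eta\sim\nu^\rho$. For $m\in\bZ$ put
\[
g^m_x=\max\{h_{x-1},\ \min\{m,h_x\}\}.
\]
Let $x(m)$ be the site with $h_{x(m)-1}\le m<h_{x(m)}$. Then $g^m$ is the
admissible function
$(\dots,h_{x(m)-1},m,h_{x(m)},\dots)$, and $g^{m+1}-g^m$ is the indicator
of $\{x(m)\}$. The pairs $(g^m,g^{m+1})$ with $x(m)=z+1$ are the steps of
$S_z(h)$.

The proof of Lemma \ref{lm:triples} works on $\bZ$ with
$\sigma^\alpha_i=\ind\{i>\alpha\}$. So $\Phi_tg^{m+1}-\Phi_tg^m$ is the
indicator of a finite interval $A_m(t)$, possibly empty. For $x\in A_m(t)$
let $Z_{m,x}$ be the argument of $\psi$ in \eqref{eq:W} for this layer. By
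finite propagation, the Poisson bound on lengths, and
$\nu_{L,k}\to\nu^\rho$, the limit of $L^{-1}EI_t$ is
\[
F(t)=E\sum_{m:\,x(m)=0}\ \sum_{x\in A_m(t)}\psi(Z_{m,x})
=E\sum_{m:\,0\in A_m(t)}\psi(Z_{m,0}).
\]
The second equality is translation invariance. Thus the left-hand side of
\eqref{eq:onesite} is at most $F(t)$ for every $t$. It remains to show that
$F(t)\to\rho\,E^\rho\psi(N_{r+1})$.

\medskip

{\bf Step 2. The layers die out.}
Let $\tilde h_x=h_{x-1}$. On any finite set of sites, $g^m$ equals $h$ for
large $m$ and equals $\tilde h$ for large $-m$. Hence
\[
M_x(t):=\#\{m:x\in A_m(t)\}=(\Phi_th)_x-(\Phi_t\tilde h)_x .
\]
From $\tilde h\le h\le\tilde h+K$ we get $0\le M_x(t)\le K$. The variables
$(\Phi_th)_0-h_0$ and $(\Phi_t\tilde h)_0-\tilde h_0$ are integrable and
have the same distribution. Therefore
\begin{equation}\label{eq:mass}
E\sum_{m:\,x(m)=0}\abs{A_m(t)}=EM_0(t)=\rho .
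\end{equation}

Let $\kappa(t)=E\,\#\{m:x(m)=0,\ A_m(t)\ne\emptyset\}$. This function is
nonincreasing. Suppose $\kappa(t)\ge\varepsilon>0$ for all $t$. By
\eqref{eq:mass}, the layers of length at most $2\rho/\varepsilon$
contribute at least $\varepsilon/2$ to $\kappa(t)$. A layer on
$(\alpha,\gamma]$ disappears if the sites $\alpha+1,\dots,\gamma+1$ are
packed while the two boundary clocks stay silent. For layers of length at
most $2\rho/\varepsilon$, this happens during $(t,t+1]$ with conditional
probability at least some $c(\varepsilon)>0$. Then
$\kappa(t+1)\le\kappa(t)-c(\varepsilon)\varepsilon/2$ for all $t$, which is
impossible. So $\kappa(t)\to0$.

\medskip

{\bf Step 3. The limit.}
Let $\eta(t)$ be the increments of $\Phi_th$, and put
\[
Z_x=\sum_{x-\ell_1<i\le x+\ell_2}\eta_i(t).
\]
This variable is distributed as $N_{r+1}$ under $\nu^\rho$. Fix $R\ge 1$.
Consider the event that no nonempty $A_m(t)=(\alpha,\gamma]$ has $\alpha$
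or $\gamma$ within distance $R+r+1$ of the origin. By translation
invariance its complement has probability at most $(4R+4r+6)\kappa(t)$.

On this event all the functions $\Phi_tg^m$ have the increments $\eta(t)$
on $[-R-r,R+r]$, and so do the backgrounds of the nonempty layers. Hence
$Z_{m,0}=Z_0$ whenever $0\in A_m(t)$. Also $M_x(t)=M_0(t)$ for
$\abs x\le R$. Since $M$ and $\psi$ are bounded, for each $\abs x\le R$,
\[
F(t)=E\bigl[M_{-x}(t)\psi(Z_0)\bigr]+o(1)
=E\bigl[M_0(t)\psi(Z_x)\bigr]+o(1)
\]
as $t\to\infty$. Average over $\abs x\le R$, and use \eqref{eq:mass} and
$M_0(t)\le K$. This gives
\[
\limsup_{t\to\infty}\,\bigl\lvert F(t)-\rho\,E^\rho\psi(N_{r+1})\bigr\rvert
\le K\,E\Bigl\lvert\frac1{2R+1}\sum_{\abs x\le R}\psi(Z_x)
-E^\rho\psi(N_{r+1})\Bigr\rvert .
\]
The right-hand side does not depend on $t$, because $\eta(t)\sim\nu^\rho$.
By ergodicity it vanishes as $R\to\infty$.
\end{proof}

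We can now prove \eqref{eq:tail}. Let $\varphi(s)=E^\rho e^{sN_r}$. Apply
Proposition \ref{pr:bias} to a bounded nondecreasing $\psi$ that equals
$s\,e^{sy}$ for $-1\le y\le K(r+1)$. Since $N_{r+1}\le N_r+K$, we get
\[
s\,\varphi'(s)\le s\,\rho r\,e^{(K+1)s}\varphi(s),\qquad s\in\bR .
\]
Integration from $0$ to $s$ gives, for either sign of $s$,
\[
\log\varphi(s)\le\frac{\rho r}{K+1}\bigl(e^{(K+1)s}-1\bigr).
\]
So the moment generating function of $N_r/(K+1)$ is bounded by that of a
Poisson variable with the same mean. The Chernoff bound for the Poisson
distribution yields
\[
\nu^\rho\{\abs{N_r-\rho r}\ge v\}
\le2\exp\Bigl(-\frac{v^2}{2(K+1)(\rho r+v/3)}\Bigr),\qquad v>0 .
\]
Only $v\le Kr$ matters, and then the denominator is at most $3K(K+1)r$.
Taking $v=y\sqrt r$ proves \eqref{eq:tail}.

The upper bound in \eqref{eq:mom} follows by integrating \eqref{eq:tail}.
In particular $E^\rho(N_r-\rho r)^4\le C(K)r^2$. Together with
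\eqref{eq:varline} and the Paley--Zygmund inequality, this gives
\[
\nu^\rho\Bigl\{(N_r-\rho r)^2\ge\tfrac12\theta(1-\theta)r\Bigr\}
\ge\frac{\theta^2(1-\theta)^2}{4C(K)} .
\]
The lower bound in \eqref{eq:mom} follows, and this completes the proof of
Theorem \ref{th:line}.

\end{document}
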